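\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Last Passage Percolation with a Wandering Defect\\ and the Moving Slow Bond Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A slow bond of any strength lowers the current of the totally asymmetric simple exclusion process. Equivalently, any reinforcement of the diagonal raises the time constant of exponential last passage percolation. We ask how far the defect can wander before this ceases to be true. If it moves by $O(\ell^{2/3})$ in time $\ell$, even just on average and along a sequence of scales, then every strength $\epsilon>0$ raises the time constant. When this bound holds at all scales, the increase is at least $\exp(-\epsilon^{-1-o(1)})$.

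The exponent $2/3$ is optimal. For each larger exponent there is a trajectory along which strong defects change the time constant and weak ones do not. A defect that performs an $\alpha$-stable random walk, $1<\alpha\le2$, is felt at all strengths if and only if $\alpha\ge 3/2$.
\end{abstract}

\section{Introduction}

Can a driven system ignore a sufficiently weak local obstacle? For the totally asymmetric simple exclusion process (TASEP) with one slow bond, Basu, Sidoravicius and Sly \cite{BSS} proved that it cannot. The effect is marginal: it becomes macroscopic only after contributions from many length scales have accumulated around the same line. It is therefore natural to ask whether it survives when the obstacle moves. We show that it survives exactly up to the roughness exponent $2/3$, this value included. Beyond it, the dynamic phase transition that was ruled out for a fixed bond does occur.

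\medskip
\noindent{\bf The slow bond problem.}
Attach independent rate one exponential weights to the sites of $\Z^2$, and let $T_n$ be the largest weight of an up-right path from $(0,0)$ to $(n,n)$. Then $\E T_n/n\to4$ \cite{Ro}. This limit is the inverse of the maximal current of TASEP, with the site $(i,j)$ recording a jump across the bond $i-j$. Slowing one bond amounts to giving the diagonal weights rate $1-\epsilon$. By \cite[Theorem 2]{BSS}, the limit then exceeds $4$ for every $\epsilon\in(0,1)$.

\medskip
\noindent{\bf A wandering defect.}
A \emph{trajectory} is any function $\phi:\Z_{\ge0}\to\Z$. Give rate $1-\epsilon$ to the weights at the \emph{defect sites}
\[
(n+\phi(n),\,n-\phi(n)),\qquad n\ge0 .
\]
In TASEP this is a blockage that changes its position as the height function grows. Let $T_n^{\epsilon}$ be the new passage time from $(0,0)$ to $(n,n)$, and put
\[
\Xi_\phi(\epsilon)=\liminf_{n\to\infty}\frac{\E T_n^{\epsilon}}{n}-4 .
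\]
We say that $\phi$ is \emph{always felt} if $\Xi_\phi(\epsilon)>0$ for all $\epsilon\in(0,1)$. A random trajectory is taken independent of the weights, and $\Xi_\phi$ is then defined conditionally on $\phi$. We measure roughness by the mean oscillation
\[
\omega(\ell)=\limsup_{n\to\infty}\frac1n\sum_{s<n}\ \max_{s\le i,j\le s+\ell}|\phi(i)-\phi(j)| .
\]
The slow bond theorem is the case $\phi\equiv0$ of our first result.

\begin{maintheorem}\label{t:felt}
If $\liminf_{\ell\to\infty}\ell^{-2/3}\omega(\ell)<\infty$, then $\phi$ is always felt. If $\omega(\ell)\le Q\ell^{2/3}$ for all $\ell\ge1$, then for every $\eta>0$ there is $C=C(Q,\eta)$ such that
\[
\Xi_\phi(\epsilon)\ge\exp(-C\epsilon^{-1-\eta})\qquad\text{for all }\epsilon\in(0,1).
\]
\end{maintheorem}

For the converse we need a way to say that a trajectory really spreads out. Let $\mathcal F_s=\sigma(\phi(n):n<s)$. Call $\phi$, deterministic or random, \emph{$\zeta$-dispersive} if there is a constant $Q$ such that, for all integers $s\ge0$ and $\ell,M\ge1$ and all intervals $I$ of length $\ell^\zeta$, almost surely
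\begin{equation}\label{e:disp}
\E\Big[\#\big\{0\le i<M:\ \phi\text{ visits $I$ during }[s+i\ell,s+(i+1)\ell)\big\}\,\Big|\,\mathcal F_s\Big]\le QM^{1-\zeta}.
\end{equation}

\begin{maintheorem}\label{t:notfelt}
If $\phi$ is $\zeta$-dispersive for some $\zeta\in(2/3,1)$, then there is $\epsilon_0>0$ such that for $\epsilon<\epsilon_0$, almost surely $\E[T_n^\epsilon\mid\phi]/n\to4$.
\end{maintheorem}

Together these results give two exact thresholds.

\begin{maintheorem}\label{t:sharp}
\begin{enumerate}
\item[(a)] Let $\zeta>0$. Every trajectory with $\sup_{i\ne j}|\phi(i)-\phi(j)|/|i-j|^\zeta<\infty$ is always felt if and only if $\zeta\le2/3$. For $\zeta>2/3$ there is such a trajectory, with steps $\pm1$, for which $\inf\{\epsilon:\Xi_\phi(\epsilon)>0\}\in(0,2/3]$.
\item[(b)] Let $\phi$ be a random walk on $\Z$ such that $n^{-1/\alpha}\phi(n)$ converges in law to a nondegenerate $\alpha$-stable variable, where $1<\alpha\le2$. If $\alpha\ge3/2$, then almost surely $\phi$ is always felt. If $\alpha<3/2$, then almost surely it is not.
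\end{enumerate}
\end{maintheorem}

\subsection{Background}

The slow bond problem goes back to Janowsky and Lebowitz \cite{JL}. Hwa and Nattermann \cite{HN} argued by renormalization that a line defect is marginally relevant. Sepp\"al\"ainen \cite{Se} found the hydrodynamic profiles in terms of the unknown maximal current. Costin, Lebowitz, Speer and Troiani \cite{CLST} predicted from a series expansion that the current drops by roughly $e^{-a/\epsilon}$.

After the solution in \cite{BSS}, Basu, Sarkar and Sly \cite{BSaS} studied the invariant measures and the Gaussian fluctuations of the pinned system. Sarkar, Sly and Zhang \cite{SSZ} proved that the effect of the diagonal vanishes faster than any power of $\epsilon$. They also noted that \cite{BSS} states no lower bound, and that its argument would give at best $\exp(-c\epsilon^{-2})$. The bound in Theorem \ref{t:felt} has the power of $\epsilon$ predicted in \cite{CLST}, up to an arbitrarily small loss.

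These works concern a straight defect. Rates that vary on the macroscopic scale, possibly discontinuously, are treated in \cite{Ca,BGS}. We are not aware of earlier results for a microscopic defect that wanders on all scales.

The threshold has a simple heuristic explanation. Suppose that $\phi$ moves by $\ell^\zeta$ in time $\ell$. Following it down to this resolution costs $\ell^{2\zeta-2}$ per unit time, by the curvature of the limit shape, and collects an extra weight of order $\epsilon\ell^{-\zeta}$ per unit time. The two powers agree at $\zeta=2/3$. For smaller $\zeta$, the cost $\ell^{-2/3}$ of confining the path to width $\ell^{2/3}$ is the dominant one, and the problem is marginal, as it is for a straight line.

\subsection{Two estimates for the unperturbed model}

Let $\mathsf T(m,n)$ be the passage time across an $m\times n$ array of rate one weights. The first estimate follows from Johansson's identification of its law \cite{Jo} and the tail bounds of Ledoux and Rider \cite[Theorem 2]{LR}; see also \cite[Section 2.1]{SSZ}.

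\begin{theorem}\label{t:onepoint}
For each $\psi>1$ there is $C$ such that $\E|\mathsf T(m,n)-(\sqrt m+\sqrt n)^2|\le Cn^{1/3}$ whenever $\psi^{-1}\le m/n\le\psi$.
\end{theorem}

The second comes from an identity of Rains \cite{Ra,EJS}. That identity is the equality case below for a model with additional nonnegative boundary weights.

\begin{theorem}\label{t:rains}
For all $m,n\ge1$ and $0<\rho_1<\rho_2<1$,
\[
\log\E\, e^{(\rho_2-\rho_1)\mathsf T(m,n)}\le\int_{\rho_1}^{\rho_2}\Big(\frac m\rho+\frac n{1-\rho}\Big)\,d\rho .
\]
\end{theorem}

\subsection{Outline of the proof}

Consider a time block of length $N$. Keeping a path within $O(N^{2/3})$ of the defect costs $O(N^{1/3})$ per block. If the defect is shifted at random over this range, a path chosen without regard to it collects an extra weight of order $\epsilon N^{1/3}$. We must multiply this gain by a large factor. Both the averaging over shifts and the way to enlarge the gain come from \cite{BSS}. One finds, at many scales, almost optimal detours which reach shifts of the defect that the main path misses.

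Our detours are built differently from those of \cite{BSS}, and no result of that paper is used. We work with a forward and a backward stationary solution. On a single time slice they are independent random walks. We ask that both walks have two peaks and a steep fall on one side, and that the two peaks of their sum be almost tied. By the duality between geodesics and time-reversed geodesics \cite{BCS,Pi}, this shape forces the paths through the two peaks to stay apart for a while and then to merge. A tie of relative precision $\epsilon$ has probability of order $\epsilon$. All that the construction needs from $\phi$ is an oscillation bound for the duration of the detour.

We then allow detours from detours, to a fixed depth $k$. With $J$ scales available, the gain is at least of order $\epsilon^{k+1}J^kN^{1/3}$. Hence $J\approx\epsilon^{-1-1/k}$ scales suffice.

Theorem \ref{t:notfelt} is proved by induction on scales, as is the upper bound of \cite{SSZ}, but it needs only upper tails. A path that moves a long way sideways loses more than the defect can pay. A path that does not will meet a dispersive defect in few sub-blocks.

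\medskip
\noindent{\bf Organisation of the paper:}
Notation and duality are in \S\,\ref{s:prelim}. The key events are defined in \S\,\ref{s:events}, where we also state a lower bound on their probability. We derive the geometry of the detours in \S\,\ref{s:alt} and prove Theorem \ref{t:felt} in \S\,\ref{s:combine}. The probability bound is proved in \S\,\ref{s:prob}. Theorem \ref{t:notfelt} is proved in \S\,\ref{s:rough} and Theorem \ref{t:sharp} in \S\,\ref{s:examples}.

\section{Notation and Preliminaries}\label{s:prelim}

\subsection{Paths and passage times}

From now on the site $(i,j)$ has \emph{time} $t=i+j$ and \emph{position} $u=i-j$. Sites are thus pairs $(t,u)$ with $t+u$ even, and a path is a function of time with steps $\pm1$. The defect sites are $(t,\Phi(t))$ for even $t\ge0$, where $\Phi(t)=2\phi(\lfloor t/2\rfloor)$.

Let $\xi$ be the unperturbed weights. As in \cite{BSS}, we realize the perturbed weight of a defect site as $\xi+\chi$. Here $\chi$ is independent of $\xi$, is zero with probability $1-\epsilon$, and is otherwise exponential of rate $1-\epsilon$. In particular $\E\chi\ge\epsilon$.

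Write $w(\gamma)$ for the sum of $\xi$ over the path $\gamma$ without its first site. Let $T(z,z')$ be the maximum of $w$ over paths from $z$ to $z'$, or $-\infty$ if there is none. By Theorem \ref{t:onepoint}, for $t\ge1$ and $|v|\le\min(t,1+t/2)$,
\begin{equation}\label{e:onepoint}
\E\big|T(z,z+(t,v))-g(t,v)\big|\le Ct^{1/3},\qquad g(t,v)=t+\sqrt{t^2-v^2}.
\end{equation}

\subsection{Stationary solutions and duality}

For $p\in\R$ put $H(p)=1+\sqrt{1+p^2}$. Let $E_\pm$ be independent exponentials with means $H(p)\pm p$; their rates add up to $1$. Let $\nu_p$ be the law of $E_+-E_-$. A \emph{stationary solution of slope $p$} is a function $f$ whose initial slice is a random walk with steps $\nu_p$, independent of $\xi$, and which afterwards satisfies
\[
f(t,u)=\xi(t,u)+\max_\pm f(t-1,u\pm1).
\]
Its \emph{dual weights} are $Y(t,u)=\min_\pm f(t+1,u\pm1)-f(t,u)$. Thus $-f$ satisfies the same recursion backward in time, with weights $Y$.

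A \emph{geodesic} of $f$ goes backward in time, always to the neighbour with the larger value of $f$. A \emph{dual geodesic} goes forward, always to the neighbour with the smaller value. Parts (i) and (ii) below are the Burke property \cite{BCS}.

\begin{lemma}\label{l:burke}
\begin{enumerate}
\item[(i)] Every slice $f(t,\cdot)$ is a random walk with steps $\nu_p$, and all increments of $f(t,u)-pu-H(p)t$ have mean zero.
\item[(ii)] The dual weights at times before $t$ are independent rate one exponentials, and are independent of the increments of $f(t,\cdot)$.
\item[(iii)] Let $\gamma$ be the geodesic from $(t,y)$, and let $\gamma^*$ be the dual geodesic from $(s,z)$, where $s<t$. If $\gamma^*(t)>y$ then $\gamma(s+1)<z$. If $\gamma^*(t)<y$ then $\gamma(s+1)>z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $\min(E_+,E_-)$ is a rate one exponential and is independent of $E_+-E_-$. Suppose that $f(t,\cdot)$ has steps $\nu_p$. The increments of $f$ along the two edges entering a site at time $t+1$ have as minimum a fresh weight, and as difference a step of $f(t,\cdot)$. So the increments along all edges between times $t$ and $t+1$ are independent, distributed as $E_+$ on rightward edges and as $E_-$ on leftward edges. Now pair these edges by their endpoint at time $t$. The minima are the dual weights at time $t$, and the differences are the steps of $f(t+1,\cdot)$. Induction gives (i) and (ii).

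For (iii), the odd integer $\gamma(r+1)-\gamma^*(r)$ can change sign between $r-1$ and $r$ only if $\gamma(r+1)=\gamma^*(r-1)$ and $\gamma(r)=\gamma^*(r)$. The same site would then carry both the larger and the smaller of two values of $f$, which is almost surely impossible. Compare the signs at $r=s$ and $r=t-1$.
\end{proof}

\subsection{Choice of parameters}

Until the end of \S\,\ref{s:prob} we fix an integer $k\ge1$, and a number $Q\ge1$ such that $\omega(\ell)\le Q\ell^{2/3}$ for infinitely many even $\ell$. Since $\omega(2\ell)\le2\omega(\ell)$, the hypothesis of Theorem \ref{t:felt} provides such a $Q$. The other parameters are chosen in the following order.

\begin{enumerate}
\item $\delta$ is a small absolute constant.
\item $K$ is large, depending on $k$ and $Q$. At a scale $\ell$ we use the units
\[
\ell\ \text{ for time},\qquad x=K\ell^{2/3}\ \text{ for position},\qquad h=K^2\ell^{1/3}\ \text{ for weight}.
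\]
Note that $xh=K^3\ell$ and $h=K^{3/2}\sqrt x$.
\item $\Lambda$ is a large even integer, depending on $K$.
\item $\theta=\epsilon/(3000K^3)$.
\item $J$ is large, depending on $\epsilon$. We take a set $\cS$ of $J$ scales and a top scale $N>\max\cS$, all even and all satisfying $\omega(\ell)\le Q\ell^{2/3}$. Each is at least $\Lambda$, and any two differ by a factor of at least $\Lambda$. Put $W=KN^{2/3}$.
\end{enumerate}
Constants $c,C$ may depend on $k,Q,K$, but not on $\epsilon$, $J$ or the scales. Constants implicit in $O(\cdot)$ are absolute. We omit rounding to lattice sites, which is negligible in the units above because $\Lambda$ is large.

\section{The Key Events}\label{s:events}

Consider the time block $[0,N]$. Keep the weights at times $1,\dots,N$ and replace all others by independent auxiliary copies. In this environment, let $a$ be a stationary solution of slope $0$ started at time $-2N$. Let $b$ be one that runs backward from time $3N$, with independent initial data.

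The \emph{value} of a path on $[-2N,3N]$ is $a$ at its first site, plus $b$ at its last site, plus the weights in between. Almost surely, distinct paths have distinct values. For an edge $e$ from a site $e^-$ at time $t$ to a site $e^+$ at time $t+1$, the largest value of a path through $e$ is
\[
Z(e)=a(e^-)+b(e^+).
\]
It is attained by the path $\pi_e$ made of the geodesic of $a$ from $e^-$ and the geodesic of $b$ from $e^+$.

Now fix a time $t\in[N/4,3N/4]$, an integer $y$, and scales $\ell_1>\dots>\ell_k$ in $\cS$. Put $\ell_0=N$, and let $x_r,h_r$ be the units of $\ell_r$.

\subsection{The profile event $R$}

Number the edges between times $t$ and $t+1$ from left to right by $\Z$, so that edge $0$ joins the positions $y$ and $y+1$. Let $A_i$ and $B_i$ be the values of $a(e^-)$ and $b(e^+)$ at edge $i$, minus their values at edge $0$. Put $Z_i=A_i+B_i$. As $i$ increases, $A$ and $B$ take turns making independent steps with law $\nu_0$.

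Define
\[
\Psi(u)=\begin{cases}\min(|u|,|u+20|),&-30\le u\le0,\\ 50u,&0\le u\le30,\end{cases}
\]
and extend $\Psi$ to be constant on $(-\infty,-30]$ and on $[30,\infty)$. Put $\Psi_0=0$ and $\Psi_r=\Psi$ for $r\ge1$. Let $e_r$ be the maximizer of $Z_i$ over $|i|\le10x_r$. We say that $R$ holds if:

\begin{enumerate}
\item[(R1)] For $0\le r\le k$ and all $i\in\Z$, both $|A_i+h_r\Psi_r(i/x_r)|$ and $|B_i+h_r\Psi_r(i/x_r)|$ are at most $\delta h_r(1+|i|/x_r)$.
\item[(R2)] We have $e_k=0$, and for $1\le r\le k$,
\[
|e_{r-1}+20x_r|\le\delta x_r,\qquad 0<Z_{e_{r-1}}-Z_{e_r}\le\theta h_r .
\]
\end{enumerate}
In the units of $\ell_r$, then, the edge $e_{r-1}$ lies near $-20$, and the edge $e_r$ lies near $0$ and is almost as good.

\subsection{The weight event $G$}

For a field of independent rate one weights and a scale $\ell$, put
\[
\hat T(u;\tau,z)=h^{-1}\big[T\big((0,ux),(\tau\ell,zx)\big)-2\tau\ell\big].
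\]
The field is \emph{regular at scale $\ell$} if the following hold.
\begin{enumerate}
\item[(G1)] For $p\in\{\pm1,\pm2,100\}$, all $0\le\tau\le2$, all $|z|\le100$ and all $u$,
\[
\hat T(u;\tau,z)\le p(z-u)+p^2\tau/2+\delta(1+|u|).
\]
\item[(G2)] For all $0\le\tau\le2$ and $|z|\le100$, some $u$ with $|u-z|\le2$ has $\hat T(u;\tau,z)\ge-\delta$.
\item[(G3)] $\hat T(29;1,-21)\ge-1250-\delta$.
\end{enumerate}
We apply this definition to the dual weights of $a$, with time counted backward from $t$, and to the dual weights of $b$, with time counted forward from $t+1$. Positions are measured from $y$. We say that $G$ holds if both fields are regular at each of the scales $\ell_0,\dots,\ell_k$.

The next bound is proved in \S\,\ref{s:prob}.

\begin{theorem}\label{t:prob}
$\P(R\cap G)\ge c\,\theta^k/W$.
\end{theorem}

\section{Almost Optimal Alternative Paths}\label{s:alt}

Write $\pi_r=\pi_{e_r}$. The key events make $\pi_r$ a local detour from $\pi_{r-1}$.

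\begin{lemma}\label{l:geom}
On $R\cap G$ the following hold, where $1\le r\le k$.
\begin{enumerate}
\item[(i)] $|\pi_0(s)-y|\le2W$ for $s\in[0,N]$, and $w(\pi_0|_{[0,N]})\ge2N-h_0$.
\item[(ii)] If $|s-t|\le\ell_r/100$, then $|\pi_r(s)-y|\le2x_r$ and $|\pi_{r-1}(s)-y+20x_r|\le2x_r$.
\item[(iii)] If $|s-t|\le\ell_r$, then $-71x_r\le\pi_{r-1}(s)-y\le-18x_r$.
\item[(iv)] If $|s-t|\ge\ell_r$, then $\pi_r(s)=\pi_{r-1}(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat times $s\le t$, where the paths are geodesics of $a$. Later times are handled in the same way with $b$. Fix $r$, use the units of $\ell_r$, measure positions from $y$, and put $\tau=(t-s)/\ell_r$.

Let $\mathcal A(u)$ be the rescaled profile $-a(t,\cdot)$, normalized to vanish at edge $0$, and let $\hat T$ refer to the dual weights. By the dual recursion, the dual geodesic from $(\tau,z)$ lands on the slice $t$ at the maximizer of
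\[
V(u)=\mathcal A(u)+\hat T(u;\tau,z).
\]
By (R1), (G1), (G2) and $\Psi_r\ge0$, for $|z|\le100$ and the listed values of $p$,
\begin{equation}\label{e:V}
V(u)\le\Psi_r(u)+p(z-u)+p^2\tau/2+3\delta(1+|u|),\qquad \max V\ge-O(\delta).
\end{equation}

Let $r\ge1$, and let $\gamma$ be $\pi_r$ or $\pi_{r-1}$. By (R2), $\gamma$ starts within $O(\delta)$ of $u_0=0$ or $u_0=-20$, respectively. In both cases
\[
\Psi(u)\le u_0-u\quad\text{for }u\le u_0,\qquad \Psi(u)\le50(u-u_0)\quad\text{for }u\ge u_0 .
\]
Take $z=u_0+\tau+\frac12$ and $p=-2$. Then \eqref{e:V} gives $V(u)\le-1+O(\delta)$ for all $u$ at or to the left of the start of $\gamma$. So the dual geodesic lands to the right of that point, and $\gamma$ passes to the left of $z$ by Lemma \ref{l:burke}(iii). Next take $z=u_0-50\tau-\frac12$ and $p=100$. Then $V(u)\le-50+O(\delta)$ at or to the right of the start of $\gamma$, so $\gamma$ passes to the right of $z$. Hence
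\[
u_0-50\tau-0.6\le\gamma\le u_0+\tau+0.6\qquad\text{for }0\le\tau\le1,
\]
which gives (ii) and (iii).

Suppose that the two geodesics have not merged by time $t-\ell_r+1$. Then some site $z$ at time $t-\ell_r$ lies strictly between their positions at time $t-\ell_r+1$. By Lemma \ref{l:burke}(iii), its dual geodesic lands between their starting points. There $\Psi(u)\le u+20+O(\delta)$, so \eqref{e:V} with $p=1$ gives $-O(\delta)\le z+20.5+O(\delta)$. Thus $z>-21$.

Dual geodesics do not cross, so the one from $(1,-21)$ also lands at some $u\le O(\delta)$. For such $u$, and with $z=-21$, the bound \eqref{e:V} with $p=-2$ gives $V(u)\le44+O(\delta)$. But (R1) and (G3) give $V(29)\ge1450-1250-O(\delta)$. This contradiction proves (iv).

For $r=0$ we have $\Psi_0=0$, and $e_0$ is within $O(\delta)$ of $0$. The first argument, with $p=\pm2$, gives $|\pi_0|\le\tau+0.6$. The weight collected by $\pi_0$ during $(0,t]$ is
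\[
a(t,\pi_0(t))-a(0,\pi_0(0))=2t+h_0\big(\max V-\mathcal A(\pi_0(t))\big)\ge2t-O(\delta)h_0,
\]
where $V$ is taken at the site $(0,\pi_0(0))$. Adding the corresponding bound for $(t,N]$ gives (i).
\end{proof}

We shall need to know that key events at different times produce the same detour.

\begin{lemma}\label{l:unique}
Let the edges $e$ and $e'$ maximize $Z$ over two sets of edges $\mathcal W$ and $\mathcal W'$. If $\pi_{e'}$ uses an edge of $\mathcal W$ and $\pi_e$ uses an edge of $\mathcal W'$, then $\pi_e=\pi_{e'}$.
\end{lemma}

\begin{proof}
If $\pi_{e'}$ uses the edge $e''\in\mathcal W$, then $Z(e')\le Z(e'')\le Z(e)$. By symmetry $Z(e)=Z(e')$, so the two paths have the same value.
\end{proof}

\section{Combining Alternatives over Scales and Locations}\label{s:combine}

\subsection{The gain in one block}

Call a time $t$ \emph{calm at scale $\ell$} if the oscillation of $\Phi$ on $[t-2\ell,t+2\ell]$ is at most $K\ell^{2/3}$. Let $J(t)$ be the number of scales in $\cS$ at which $t$ is calm. For a path $\pi$ on $[0,N]$, let $L_m(\pi)$ be the number of even $s\in[1,N]$ with $\pi(s)=\Phi(s)+m$.

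\begin{proposition}\label{p:block}
Suppose that $|\Phi|\le W$ on $[0,N]$, and let $m$ be uniform on the even integers of $[-3W,3W]$. There is a random path $\pi^m$ on $[0,N]$, with endpoints in $[-3W,3W]$, such that
\[
\E\big[w(\pi^m)+\epsilon L_m(\pi^m)\big]\ge2N-CN^{1/3}+\frac{c\,\epsilon^{k+1}}{W}\sum_{N/4\le t\le3N/4}\binom{J(t)}{k}.
\]
The path depends only on $m$, the weights $\xi$ at times $1,\dots,N$, and independent auxiliary randomness.
\end{proposition}

\begin{proof}
\textbf{Step 1: chains.}
For each $\ell\in\cS$ take a periodic family of time intervals, called \emph{slots}, of length $\ell/100$ and period $4\ell$. Shift these families independently and uniformly. A \emph{chain} is a tuple $(t,y,\ell_1>\dots>\ell_k)$ such that:
\begin{itemize}
\item $t\in[N/4,3N/4]$ and $|y|\le W$;
\item at each of the scales $\ell_1,\dots,\ell_k$, the time $t$ is calm and lies in a slot;
\item the corresponding event $R\cap G$ holds.
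\end{itemize}
Summing Theorem \ref{t:prob} over $y$ gives
\begin{equation}\label{e:chains}
\E\,\#\{\text{chains}\}\ge c\,\theta^k\sum_{N/4\le t\le3N/4}\binom{J(t)}k .
\end{equation}
If there is no chain, let $\pi^m$ be the geodesic from $(0,0)$ to $(N,0)$. In Steps 2--4 we assume that there is one.

\smallskip
\textbf{Step 2: the tree.}
The \emph{label of depth $r$} of a chain is the list of its first $r$ scales together with the slots containing $t$. We claim that its path $\pi_r$ depends only on this label. Consider two chains with data $(t,y)$ and $(t',y')$.

For $r=0$, both paths stay in $[-3W,3W]$ during $[0,N]$ by Lemma \ref{l:geom}(i). So Lemma \ref{l:unique} applies, with the windows that define $e_0$. For $r\ge1$, suppose that the labels of depth $r$ agree. By induction the chains have the same $\pi_{r-1}$. Since $|t-t'|\le\ell_r/100$, Lemma \ref{l:geom}(ii) gives $|y-y'|\le4x_r$. It also shows that, throughout the slot, each of the two paths $\pi_r$ is within $6x_r$ of both $y$ and $y'$. Lemma \ref{l:unique} applies again and proves the claim.

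The labels therefore form a rooted tree in which each node $\nu$ carries a path $\pi_\nu$. For a node $\nu$ of depth $r\ge1$, write $\ell_\nu,x_\nu,h_\nu$ for its last scale and the associated units, and $S_\nu$ for its last slot. Choose one chain with this label, with data $(t_\nu,y_\nu)$, and put
\[
I_\nu=[t_\nu-\ell_\nu,t_\nu+\ell_\nu],\qquad \cM_\nu=\{m\in2\Z:\ |m+\Phi(t_\nu)-y_\nu|\le4x_\nu\}\subset[-3W,3W].
\]
By Lemma \ref{l:geom}(iv) and (R2), $\pi_\nu$ agrees with the path of its parent outside $I_\nu$, and its weight is smaller by at most $\theta h_\nu$.

\smallskip
\textbf{Step 3: compatibility.}
Let $\nu'$ be a child of a node $\nu$ other than the root. Then $t_{\nu'}\in S_\nu$, so $I_{\nu'}\subset I_\nu$. By Lemma \ref{l:geom}(ii), $\pi_\nu(t_{\nu'})$ is within $2x_\nu$ of $y_\nu$ and within $22x_{\nu'}$ of $y_{\nu'}$. Since $t_\nu$ is calm, every $m\in\cM_{\nu'}$ satisfies
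\[
|m+\Phi(t_\nu)-y_\nu|\le3x_\nu+26x_{\nu'}\le4x_\nu .
\]
Hence $\cM_{\nu'}\subset\cM_\nu$.

Now let $\nu'$ be a child of any node $\nu$. By Lemma \ref{l:geom}(iii) and calmness,
\begin{equation}\label{e:layer}
13x_{\nu'}\le\Phi(s)+m-\pi_\nu(s)\le76x_{\nu'}\qquad\text{for all }m\in\cM_{\nu'},\ s\in I_{\nu'} .
\end{equation}
Call a node $\nu'$ \emph{active for $m$} if $m\in\cM_{\nu'}$. Two active siblings have disjoint intervals. If their scales differ, this follows from \eqref{e:layer}. If their scales agree, it follows from the spacing of the slots.

\smallskip
\textbf{Step 4: the gain.}
Construct $\pi^m$ from the root path on $[0,N]$ as follows. Go through the active nodes in order of depth, and for each one replace the current path on $I_\nu$ by $\pi_\nu$. By Step 3, just before this replacement the current path agrees on $I_\nu$ with the path of the parent. So the replacement costs at most $\theta h_\nu$.

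Let $s\in S_\nu$ be even and put $m=\pi_\nu(s)-\Phi(s)$. By Lemma \ref{l:geom}(ii) and calmness, $\nu$ is active for $m$. By \eqref{e:layer}, $s$ lies in the interval of no child of $\nu$ that is active for $m$. Hence $\pi^m(s)=\Phi(s)+m$, and the pair $(s,m)$ arises in this way from no other node.

Each $S_\nu$ contains at least $\ell_\nu/300$ even times, and $|\cM_\nu|\le5x_\nu$. Writing $w_0$ for the weight of the root path on $[0,N]$, we get
\[
\sum_m\big[w(\pi^m)+\epsilon L_m(\pi^m)-w_0\big]\ \ge\ \sum_{\nu\ne\text{root}}\Big(\frac{\epsilon\ell_\nu}{300}-5\theta x_\nu h_\nu\Big)=\frac{\epsilon}{600}\sum_{\nu\ne\text{root}}\ell_\nu .
\]
A node $\nu$ of depth $k$ is the label of at most $\ell_\nu$ chains, because $t$ lies in $S_\nu$ and, as $e_k=0$, the path $\pi_\nu$ and the time $t$ determine $y$. So the last sum is at least the number of chains.

Finally, $w_0\ge2N-h_0$ by Lemma \ref{l:geom}(i), and the case with no chain is controlled by \eqref{e:onepoint}. Averaging over $m$ and using \eqref{e:chains} completes the proof.
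\end{proof}

\subsection{Proof of Theorem \ref{t:felt}}

For every $\ell$ we have $\limsup_n|\phi(n)|/n\le O(\omega(\ell)/\ell)$. Hence $\phi(n)=o(n)$. Put $t_i=(2i+1)N$. We use the blocks $[t_i,t_i+N]$, $i\ge0$, and join them across the gaps between them.

First we choose where to put each block. Let $c_{-1}=0$, and let $c_i$ be the point nearest to $\Phi(t_i)$ among the even integers within $W$ of $c_{i-1}$. Then $c_i=o(i)$. For $i\ge1$ the lags $d_i=|c_i-\Phi(t_i)|$ satisfy
\[
d_i\le d_{i-1}+|\Phi(t_i)-\Phi(t_{i-1})|-W\,\mathbf 1_{\{d_i>0\}} .
\]
Summing this, we see that the indices with $d_i>0$ have upper density $O(\omega(N)/W)=O(Q/K)$. Call block $i$ \emph{good} if $d_i=0$ and $\Phi$ oscillates by at most $W$ on it. By Markov's inequality, the blocks that are not good have upper density $O(Q/K)$.

Similarly, for each $\ell\in\cS$, the times that are not calm at scale $\ell$ have upper density $O(Q/K)$. So the same bound holds for the times with $J(t)<J/2$. The middle halves of the blocks have density $1/4$. Since $K$ is large, the times that lie in the middle half of a good block and have $J(t)\ge J/2$ have lower density at least $1/8$.

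In a good block, take an independent uniform $m$, and put the origin at $(t_i,c_i-m)$. In these coordinates the weights are i.i.d.\ and independent of $m$, and the defect is at $\Phi(t_i+\cdot)-\Phi(t_i)+m$. So we may use the path of Proposition \ref{p:block}. In any other block, use the geodesic from $(t_i,c_i)$ to $(t_i+N,c_i)$.

Join the origin to the first piece, and each piece to the next, by geodesics. The endpoints of a joining geodesic are independent of the weights in its gap, and their positions differ by at most $13W$. By \eqref{e:onepoint}, its expected weight is at least $2N-CN^{1/3}$. We can stop at time $2n-o(n)$ and complete the path to $(2n,0)$, since $c_i=o(i)$ and weights are nonnegative.

The whole path is independent of the extra weights $\chi$, so it collects at least $\epsilon$ in expectation at each defect site that it visits. Therefore, for $J\ge4k$,
\[
\Xi_\phi(\epsilon)\ge N^{-2/3}\big(c\,\epsilon^{k+1}J^k-C\big).
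\]
With $J=\lceil C'\epsilon^{-1-1/k}\rceil$ and $C'$ large, this gives $\Xi_\phi(\epsilon)\ge N^{-2/3}>0$. If $\omega(\ell)\le Q\ell^{2/3}$ at every scale, take $\cS=\{\Lambda,\dots,\Lambda^J\}$, $N=\Lambda^{J+1}$ and $k\ge1/\eta$. This gives the stated bound. \qed

\section{Probability Bounds for $G$ and $R$}\label{s:prob}

The profiles $a(t,\cdot)$ and $b(t+1,\cdot)$ and the two fields of dual weights are independent. This follows from Lemma \ref{l:burke}(ii), together with the fact that $a$ up to time $t$ and $b$ from time $t+1$ on use disjoint weights. So $R$ and $G$ are independent. Theorem \ref{t:prob} thus follows from Lemma \ref{l:G}, applied to $2k+2$ events, and Proposition \ref{p:R}.

\subsection{Bounding the probability of $G$}

We compare with stationary solutions of several slopes, a method that goes back to \cite{CG,BCS}.

\begin{lemma}\label{l:G}
If $K$ and then $\Lambda$ are large enough, a field of independent rate one weights is regular at a given scale $\ell\ge\Lambda$ with probability at least $1-1/(4k+4)$.
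\end{lemma}

\begin{proof}
Fix $p\in\{0,\pm1,\pm2,100\}$ and put $p'=ph/x=pK\ell^{-1/3}$. Let $f$ be a stationary solution of slope $p'$ started at time $0$, with $f(0,0)=0$. Put $\tilde f(t,u)=f(t,u)-p'u-H(p')t$ and $\delta'=\delta/1000$. We claim that, with probability $1-O(K^{-3/2})$,
\begin{equation}\label{e:flat}
|\tilde f|\le\delta'h\ \text{ on }[0,2\ell]\times[-100x,100x],\qquad |\tilde f(0,u)|\le\delta'h(1+|u|/x)\ \text{ for all }u .
\end{equation}
The second bound follows from Kolmogorov's inequality on dyadic ranges, since $h=K^{3/2}\sqrt x$.

For the first, put $v=-p'/\sqrt{1+p'^2}$, so that $g(1,v)-p'v=H(p')$. For a site $z$ with time at most $2\ell$, let $z'$ be the site reached from $z$ at time $2\ell$ by moving with velocity $v$. Then
\[
\tilde f(z')-\tilde f(z)\ge T(z,z')-g(z'-z)-O(1).
\]
The left side has mean zero, so by \eqref{e:onepoint} its $L^1$ norm is $O(\ell^{1/3})$. Apply this with $z=(0,0)$, and then use Doob's inequality on the slice $2\ell$. It follows that the maximum of $|\tilde f(2\ell,u)|$ over $|u|\le600x$ has expectation $O(\sqrt x)$.

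Now suppose that $\tilde f(z)>\delta'h/2$ somewhere in the box, and take the earliest such $z$, leftmost in case of a tie. The weights after that time are still fresh. So with conditional probability at least $1/2$ we have $\tilde f(z')\ge\delta'h/2-O(\ell^{1/3})$. Hence $\max\tilde f\le\delta'h/2$ on the box, except with probability $O(\sqrt x/h)$.

By Lemma \ref{l:burke}, $-f$ is a stationary solution of slope $-p'$ running backward from time $2\ell$. The same argument therefore bounds $\tilde f(2\ell,0)-\min\tilde f$. This proves \eqref{e:flat}.

We have $T((0,u),z)\le f(z)-f(0,u)$ and $H(p')\le2+p'^2/2$. So \eqref{e:flat} gives
\[
\hat T(u;\tau,z)\le p(z-u)+p^2\tau/2+\delta'(2+|u|),
\]
which implies (G1). For (G2), take $p=0$ and let $u$ be the endpoint of the geodesic of $f$ from $(\tau,z)$. Then $\hat T(u;\tau,z)\ge-\delta'(2+|u|)$. The last display with $p=\pm1$ now forces $|u-z|\le2$, and so $\hat T\ge-\delta$. Finally, (G3) fails with probability $O(K^{-2})$ by \eqref{e:onepoint}, because $g(\ell,50x)=2\ell-1250h+o(1)$ as $\ell\to\infty$.
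\end{proof}

\subsection{Bounding the probability of $R$}

We begin with a persistence estimate for the walks $A$, $B$ and $Z=A+B$ of \S\,\ref{s:events}. It holds in the same way for negative indices, and for the increments after any fixed index.

\begin{lemma}\label{l:persist}
There are absolute constants $c_0,K_0>0$ such that, for $1\le n\le m$, with probability at least $c_0\sqrt{n/m}$ all of the following hold:
\begin{enumerate}
\item[(i)] $Z_i<\sqrt n$ for $0\le i\le m$, and $Z_m\le\sqrt n-c_0\sqrt m$;
\item[(ii)] $|A_i|+|B_i|\le K_0(\sqrt\varrho+i/\sqrt\varrho)$ for all $i\ge0$ and both $\varrho\in\{n,m\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants in this proof are absolute. Let $\sigma$ be the first index with $Z_i\ge\sqrt n$, and put $M_s=\max_{i\le s}(|A_i|+|B_i|)$. The walk $Z$ stays below a level $d>0$ for $s$ steps with probability at most $C(1+d)/\sqrt s$ \cite[\S5.1]{LL}. With the Burkholder--Rosenthal inequality, this gives
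\[
\E M_{\sigma\wedge s}^{2q}\le C\,\E(\sigma\wedge s)^q\le C\sqrt n\,s^{q-1/2},\qquad q\in\{1,3/2\}.
\]

Let $D=\sqrt n-Z_m$. Optional stopping gives $\E[D;\sigma>m]\ge\sqrt n$. For small $c$, the event $\{D<c\sqrt m\}$ contributes at most half of this. Also $\E[D^2;\sigma>m]\le C\sqrt{nm}$. By Cauchy--Schwarz, (i) has probability at least $c\sqrt{n/m}$.

We next claim that
\[
\E[M_s^2;\sigma>m]\le Cs\sqrt{n/m}\qquad\text{for all }s\ge n.
\]
If $s\le m/2$, the Markov property at time $s$ bounds the left side by $Cm^{-1/2}\E[M^2_{\sigma\wedge s}(\sqrt n+M_{\sigma\wedge s})]$. If $s>m/2$, the Markov property at time $m$ bounds it by $2\E M^2_{\sigma\wedge m}+Cs\,\P(\sigma>m)$. In both cases the claim follows.

If (ii) fails for $\varrho$, then $M_{2^l\varrho}>K_02^{l-1}\sqrt\varrho$ for some $l\ge0$. By Chebyshev's inequality, the probability that this happens and that $\sigma>m$ is at most $CK_0^{-2}\sqrt{n/m}$. Take $K_0$ large.
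\end{proof}

\begin{proposition}\label{p:R}
$\P(R)\ge c\,\theta^k/W$.
\end{proposition}

\begin{proof}
We reveal the walks outward from edge $0$. Put $\kappa=\delta/400$, $n_{k+1}=1$, and $n_r=30x_r$ for $1\le r\le k$. Let $R_{k+1}$ be the event that $Z_{\pm1}\le-1$ and $|A_{\pm1}|+|B_{\pm1}|\le2$, and put $e_k=0$. For $1\le r\le k$, let $R_r$ be the following event, which depends only on the walks in $[-n_r,n_r]$.
\begin{enumerate}
\item[(a)] For $|i|\le n_r$, both $A_i$ and $B_i$ are within $\delta h_r/2$ of $-h_r\Psi(i/x_r)$.
\item[(b)] For $|i|\le n_r$, the bounds (R1) hold at the scales $\ell_{r+1},\dots,\ell_k$.
\item[(c)] The conditions (R2) hold for the indices $r,\dots,k$, where $e_{r-1}$ is read as the maximizer of $Z$ over $[-n_r,n_r]$.
\end{enumerate}
On $R_r$ we have $Z_{\pm n_r}\le Z_{e_{r-1}}-\sqrt{n_r}$, since $Z_{e_{r-1}}\ge0$ and $\Psi(\pm30)\ge10$.

We shall use the following observation. If the bound (R1) at scale $\ell_r$ holds at an index with $|i|\ge\kappa x_r$, then it holds at that index at every smaller scale. Indeed, it gives $|A_i|,|B_i|\le C|i|h_r/x_r$, and the slope $h/x=K\ell^{-1/3}$ grows by a factor of at least $\Lambda^{1/3}$ from each scale to the next smaller one.

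We now show that
\begin{equation}\label{e:step}
\P(R_r)\ge c\,\theta\,\frac{n_{r+1}}{n_r}\,\P(R_{r+1}).
\end{equation}
Condition on the walks in $[-n,n]$, where $n=n_{r+1}$, and assume $R_{r+1}$. Write $x=x_r$, $h=h_r$ and $n'=\kappa x$.

\smallskip
\textbf{Step 1: persistence.}
Apply Lemma \ref{l:persist} on both sides of $[-n,n]$, with $m=n'-n$. With probability at least $cn/n_r$ we get
\[
Z_i<Z_{e_r}\ \text{ for }n\le|i|\le n',\qquad Z_{\pm n'}\le Z_{e_r}-c_0\sqrt m,\qquad |A_i|+|B_i|\le\kappa h\ \text{ for }|i|\le n' .
\]
The last bound uses (ii) with $\varrho=m$, and the fact that $K$ and $\Lambda$ are large. Using (ii) with $\varrho=n$, we also get $|A_i-A_{\pm n}|\le K_0|i|/\sqrt n$ for $n\le\pm i\le n'$, and likewise for $B$. If $r<k$, this is at most $\frac\delta2h_{r+1}|i|/x_{r+1}$, since $K$ is large. So (R1) persists on this range at scale $\ell_{r+1}$, and hence at all smaller scales.

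\smallskip
\textbf{Step 2: the shape.}
For $n'\le\pm i\le n_r$, ask that the increments of $A$ and of $B$ from $\pm n'$ to $i$ differ from those of $-h\Psi(\cdot/x)$ by less than $c_0\sqrt{n'}/4$. By Donsker's theorem this has probability at least $c$. Call it the \emph{tube event}. On it:
\begin{itemize}
\item $A$ and $B$ are within $52\kappa h$ of $-h\Psi(\cdot/x)$ on all of $[-n_r,n_r]$;
\item $Z_i<Z_{e_r}$ for $-8x\le i\le-n'$ and for $n'\le i\le n_r$, and $Z_i\le-15h$ for $-12x\le i\le-8x$;
\item the maximum of $Z$ over $[-n_r,-12x]$ is attained within $\delta x$ of $-20x$, and it is within $105\kappa h$ of $Z_{e_r}$.
\end{itemize}

\smallskip
\textbf{Step 3: the tie.}
A step with law $\nu_0$ is a centred Gaussian whose variance is exponential with mean $8$. Condition on these variances for the steps of $A$ in $[-12x,-8x]$. Their sum $\Sigma$ lies in $[x,100x]$ with probability tending to one as $x\to\infty$. The total increment $\Gamma=A_{-12x}-A_{-8x}$ is then $N(0,\Sigma)$, and is independent of the remaining randomness. Adding $\Delta$ to $\Gamma$ adds $\Delta$ to $A$ on the left of $-12x$. It adds an amount between $0$ and $\Delta$ on $[-12x,-8x]$, and changes nothing else.

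With probability at least $c$, the remaining randomness is such that $\Sigma\in[x,100x]$ and some value $\Gamma_0$ of $\Gamma$ produces the tube event. The values of $\Gamma$ for which
\[
0<\max_{[-n_r,-12x]}Z-Z_{e_r}\le\theta h
\]
form an interval of length $\theta h$, lying within $106\kappa h$ of $\Gamma_0$. For these values (a) and (c) hold, and (b) follows from Step 1 and the observation above. This interval lies within $C\sqrt x$ of $0$, where the density of $\Gamma$ is at least $c/\sqrt x$. So it has probability at least $c\theta$, which proves \eqref{e:step}.

\smallskip
Finally, assume $R_1$ and apply Lemma \ref{l:persist} on both sides of $[-n_1,n_1]$, with $n=n_1$ and $m=10W$. Part (i) shows that $e_0$ is the maximizer over $|i|\le10W$. Part (ii) with $\varrho=n$ extends (R1) to all indices at scale $\ell_1$, and hence at the smaller scales. Part (ii) with $\varrho=m$ gives (R1) at scale $\ell_0$. Thus $\P(R)\ge c\,(n_1/W)\,\P(R_1)$. Multiplying this by \eqref{e:step} for $r=1,\dots,k$ proves the proposition.
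\end{proof}

\section{Rough Defects Need Not Be Felt}\label{s:rough}

In this section we prove Theorem \ref{t:notfelt}. The parameters of \S\,\ref{s:prelim} are no longer in use, and constants $C$ are absolute.

A \emph{block of length $\ell$} is a set of times $[2s,2s+2\ell)$. For a path $\gamma$, let $\hat w(\gamma)$ be the sum of $\xi-2$ over all its sites. Define $\hat w^\epsilon(\gamma)$ in the same way with the perturbed weights. Let $\ran(\gamma)$ be the number of positions that $\gamma$ visits. If $\gamma$ is cut into consecutive pieces, then $\ran(\gamma)$ is at most the sum of their ranges.

\subsection{Paths in the bulk}

For a block $\cB$ of length $\ell$, a finite set $U$ of positions and $\mu>0$, put
\[
V(\cB,U,\mu)=\max_{\gamma\subset\cB\times U}\big[\hat w(\gamma)+\mu\ran(\gamma)\big]_+ .
\]

\begin{lemma}\label{l:bulk}
If $\mu\le1/10$ and $0<\lambda\le\mu/3$, then
\[
\log\E e^{\lambda V(\cB,U,\mu)}\le C\lambda\big(\mu^{-1}\log(2\ell|U|)+\mu^2\ell\big).
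\]
\end{lemma}

\begin{proof}
For two sites with displacement $(t,v)$ that can be joined by a path, let $T^\circ$ be their passage time with both endpoints included. By symmetry take $v\ge0$. Apply Theorem \ref{t:rains} with $[\rho_1,\rho_2]=[\frac12+\mu,\frac12+2\mu]$. The integrand is
\[
\frac{t+2-v(2\rho-1)}{2\rho(1-\rho)}\le(t+2)(2+C\mu^2)-4\mu v .
\]
Hence $\E\exp\big(\mu(T^\circ-2t+\mu|v|)\big)\le\exp(C+C\mu^3t)$.

Let $V'$ be the maximum of $[T^\circ-2t+\mu|v|]_+$ over such pairs of sites in $\cB\times U$. Summing over pairs gives $\E e^{\mu V'}\le C(\ell|U|)^2e^{C\mu^3\ell}$. Cutting a path at a leftmost and a rightmost site shows that $V\le3V'+\mu$. The lemma follows by Jensen's inequality.
\end{proof}

\subsection{Induction on scales}

Fix $\beta\in(1/3,2\zeta-1)$. Note that $\beta>1-\zeta$. For a small $\kappa>0$ and a large integer $\ell_0$, define
\[
M_j=\lceil\ell_j^\kappa\rceil,\qquad\ell_{j+1}=M_j\ell_j,\qquad\sigma_j=\ell_j^\beta,\qquad\mu_j=\ell_j^{-(1-\beta)/2}.
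\]
We take $\kappa$ so small that $\beta(1+\kappa)<1$ and, as $\ell_j\to\infty$,
\begin{equation}\label{e:param}
M_j\sigma_j\log\ell_j=o(\mu_{j+1}\ell_j^\zeta),\qquad M_j\log\ell_j=o(\mu_{j+1}\sigma_{j+1}).
\end{equation}
The first relation is possible because $\beta<2\zeta-1$, and the second because $\beta>1/3$.

For a block $\cB$ of length $\ell_j$, put
\[
X_j(\cB)=\max_\gamma\big[\hat w^\epsilon(\gamma)+\mu_j\ran(\gamma)\big]_+ ,
\]
where $\gamma$ ranges over the paths whose times lie in $\cB$ and which contain a defect site. Let $\mathcal G(\cB)$ be the $\sigma$-field generated by the trajectory and the weights at times before $\cB$.

\begin{proposition}\label{p:induction}
If $\ell_0$ is large and then $\epsilon$ is small, then for every $j\ge0$ and every block $\cB$ of length $\ell_j$,
\[
\E\big[e^{X_j(\cB)/\sigma_j}\,\big|\,\mathcal G(\cB)\big]\le\ell_j .
\]
\end{proposition}

\begin{proof}
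For a block $\cB$ of length $\ell$, let $U$ be the set of positions within $2\ell$ of the position of a defect site in $\cB$. It depends only on $\phi$ and has at most $5\ell^2$ elements. All the paths in the definition of $X_j(\cB)$ lie in $\cB\times U$.

For $j=0$, bound $X_0(\cB)$ by $V(\cB,U,\mu_0)$ plus the sum of the $\ell_0$ extra weights $\chi$ in $\cB$. Given $\phi$, the first term contributes a factor at most $e^C$ by Lemma \ref{l:bulk}. The second contributes a factor that tends to $1$ as $\epsilon\to0$. This gives the base case.

Assume the bound for $j$. Let $\cB$ have length $\ell_{j+1}$, and split it into blocks $\cB_1,\dots,\cB_M$ of length $\ell_j$, where $M=M_j$. Put $L=2\sigma_j\log\ell_j$ and
\[
S_1=\sum_iV(\cB_i,U,2\mu_{j+1}),\qquad S_2=\sum_i\big(X_j(\cB_i)-L\big)_+ .
\]
Cut a path $\gamma$ into its pieces in the $\cB_i$, and let $\nu(\gamma)$ be the number of pieces that contain a defect site. Bound those pieces using $X_j(\cB_i)$, which is allowed since $2\mu_{j+1}\le\mu_j$. Bound the others using $V$. This gives
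\[
\hat w^\epsilon(\gamma)+\mu_{j+1}\ran(\gamma)\le S_1+S_2+L\nu(\gamma)-\mu_{j+1}\ran(\gamma).
\]

If $\ran(\gamma)>\ell_j^\zeta$, the last two terms have a negative sum, by \eqref{e:param} and $\nu\le M$. Otherwise, let $(2n,2\phi(n))$ be the first defect site on $\gamma$. Then $\nu(\gamma)\le1+N_n$. Here $N_n$ counts the sub-blocks, after the one containing time $2n$, during which $\phi$ visits the interval of length $\ell_j^\zeta$ centred at $\phi(n)$. Therefore
\[
X_{j+1}(\cB)\le S_1+S_2+S_3,\qquad S_3=L\big(1+\max_nN_n\big),
\]
where the maximum is over the $\ell_{j+1}$ values of $n$ with $2n\in\cB$. We bound the exponential moments of the three terms at $\lambda=3/\sigma_{j+1}$, conditionally on $\mathcal G(\cB)$.

Given $\phi$, the terms of $S_1$ are independent. Lemma \ref{l:bulk}, \eqref{e:param} and the identity $\mu_{j+1}^2\ell_{j+1}=\sigma_{j+1}$ give $\E e^{\lambda S_1}\le C$.

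For $S_2$, note that $\lambda\le1/\sigma_j$. Successive conditioning and the induction hypothesis give
\[
\E e^{\lambda S_2}\le\big(1+\ell_je^{-L/\sigma_j}\big)^M=(1+1/\ell_j)^M\le e .
\]

For $S_3$ we use Khasminskii's argument. By \eqref{e:disp}, at the end of any sub-block the conditional expected number of later sub-blocks with a visit to a given interval is at most $D=QM^{1-\zeta}$. Summing over the times of $q$ successive visits gives $\E\binom{N_n}q\le D^q$. Hence $\E(1+\frac1{2D})^{N_n}\le2$. Since $\lambda L=6M^{-\beta}\log\ell_j$ and $\beta>1-\zeta$, we have $e^{\lambda L}\le1+\frac1{2D}$ for large $\ell_0$. Summing over $n$ gives $\E e^{\lambda S_3}\le4\ell_{j+1}$.

By H\"older's inequality, the conditional expectation of $e^{X_{j+1}(\cB)/\sigma_{j+1}}$ is at most $(C\ell_{j+1})^{1/3}$. This is at most $\ell_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:notfelt}]
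Let $X_j=X_j([0,2\ell_j))$. Since $\sum_j1/\ell_j<\infty$, Proposition \ref{p:induction} and the Borel--Cantelli lemma show that almost surely $\E[e^{X_j/\sigma_j}\mid\phi]\le\ell_j^2$ for all large $j$. For such $j$ we get $\E[X_j\mid\phi]\le2\sigma_j\log\ell_j$.

Given a large $n$, take the least $j$ with $\ell_j>n$. Then $\ell_j\le2n^{1+\kappa}$, so $\sigma_j\log\ell_j=o(n)$. A path either avoids the defect or is controlled by $X_j$. Hence
\[
T_n\le T_n^\epsilon\le\max(T_n,\,4n+2+X_j).
\]
Since $\E|T_n-4n|\le Cn^{1/3}$, the theorem follows.
\end{proof}

\section{The Two Thresholds}\label{s:examples}

\begin{proof}[Proof of Theorem \ref{t:sharp}(a)]
For $\zeta\le2/3$, apply Theorem \ref{t:felt}. For the converse, fix an odd integer $q\ge3$ and an integer $d\ge2$. Consider the substitution that replaces $+$ by $q$ runs of $d$ equal signs, alternately $+$ and $-$ and starting with $+$, and replaces $-$ by the opposite word. Iterating from $+$ gives an infinite word. Let $\phi(n)$ be the sum of its first $n$ letters, and put $\zeta'=\log d/\log(qd)$.

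Call $[i(qd)^j,(i+1)(qd)^j]$ a \emph{$j$-interval} and $[id^j,(i+1)d^j]$ a \emph{$j$-cell}. Two facts follow by induction. During each $j$-interval, $\phi$ goes from one end of a $j$-cell to the other without leaving it. Within one $(j+r)$-interval, each $j$-cell is crossed by either none or exactly $q^r$ of the $j$-intervals. The first fact gives $|\phi(n)-\phi(n')|\le2d\,|n-n'|^{\zeta'}$.

To check \eqref{e:disp}, take the least $j,r\ge0$ with $(qd)^j\ge\ell$ and $(qd)^r\ge M$. An interval $I$ of length $\ell^{\zeta'}$ meets at most three $j$-cells. The range $[s,s+M\ell)$ is covered by two $(j+r)$-intervals. Among the $j$-intervals that they contain, $\phi$ therefore visits $I$ during at most $6q^r\le6(qdM)^{1-\zeta'}$. Each of these meets at most $qd+2$ of the intervals of length $\ell$ in \eqref{e:disp}. So $\phi$ is $\zeta'$-dispersive.

We have $\zeta'>2/3$ exactly when $d>q^2$. With $d=q^2+1$, the exponent $\zeta'$ tends to $2/3$ as $q\to\infty$, so we can arrange that $2/3<\zeta'\le\zeta$. Theorem \ref{t:notfelt} then shows that $\Xi_\phi(\epsilon)=0$ for small $\epsilon$.

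On the other hand, all the defect sites lie on a single path, and $\phi(n)=o(n)$. Following this path gives $\Xi_\phi(\epsilon)\ge1+(1-\epsilon)^{-1}-4$, which is positive for $\epsilon>2/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}(b)]
Take $\phi(0)=0$; a fixed starting point changes nothing below. We use two classical facts \cite{IL}. The moments of $\ell^{-1/\alpha}|\phi(\ell)|$ of any order below $\alpha$ are bounded. By the local limit theorem, $\sup_u\P(\phi(n)=u)\le Cn^{-1/\alpha}$. Here constants depend on the step law.

The steps have mean zero, so Doob's inequality gives $\E\max_{i\le\ell}|\phi(i)|\le C\ell^{1/\alpha}$. By the ergodic theorem, almost surely $\omega(\ell)\le C\ell^{1/\alpha}$ for all $\ell$. If $\alpha\ge3/2$, Theorem \ref{t:felt} applies.

Let $\alpha<3/2$ and $\zeta=1/\alpha$. Suppose that the walk visits an interval $I$ of length $\ell^\zeta$ during $[s+i\ell,s+(i+1)\ell)$. By the strong Markov property, with probability at least $1/2$ it is within $C\ell^\zeta$ of $I$ at time $s+(i+1)\ell$. So, given $\mathcal F_s$, such a visit has probability at most
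\[
C\ell^\zeta\big((i+1)\ell\big)^{-\zeta}=C(i+1)^{-\zeta}.
\]
Summing over $i<M$ gives \eqref{e:disp}, and Theorem \ref{t:notfelt} applies.
\end{proof}

\noindent{\bf Remark:}
With $q=3$, the trajectory in the proof of part (a) is always felt when $d\le9$ and has a positive critical strength when $d\ge10$.

\medskip
\noindent{\bf Remark:}
Three questions are left open. The threshold exponent is determined, but we do not decide the case of oscillations $\ell^{2/3}$ times a slowly diverging factor. We do not remove the $\eta$ from Theorem \ref{t:felt}; our constants depend on the depth $k$, which stays fixed as $\epsilon\to0$. Finally, the proof of Theorem \ref{t:felt} relies on the Burke property, and we make no claim for general weight distributions.

\end{document}
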